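\documentclass[oneside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Quasi-Clifford Algebras and Sums of Squares]{Quasi-Clifford Algebras, Quadratic Forms over $\mathbb{F}_2$, and Real Formulas for Sums of Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The problem of Hurwitz asks for the smallest $N$ for which there is an identity
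$$(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)=z_1^2+\dots+z_N^2,$$
where $z_1,\dots,z_N$ are real bilinear forms in $x$ and $y$. The Clifford algebra construction of Hurwitz and Radon gives $N=O(n^2/\log n)$. To our knowledge this has remained the best upper bound over the real numbers. We prove that for all large $n$ one can take
$$N\leq n^2\exp\bigl(-(\log n)^{3/10}\bigr).$$
Our identities are explicit and have coefficients in $\mathbb{Z}[\frac12]$.

They are obtained from systems of unit vectors labeled by the vectors of a quadratic space over $\mathbb{F}_2$. With the help of quasi-Clifford algebras we show that such systems can be multiplied repeatedly, while the quadratic space stays small.

The same construction yields graphs whose quantum independence number is exponential in their Shannon capacity.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $R$ denotes a commutative ring in which $2$ is invertible. The case we have in mind is $R=\mathbb{R}$. A \emph{formula of size} $[r,s,N]$ over $R$ is a polynomial identity
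$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=z_1^2+\dots+z_N^2,$$
in which each $z_i$ is a bilinear form in $x$ and $y$ with coefficients in $R$. By $r*_Rs$ we denote the smallest $N$ for which such a formula exists. The problem of finding this number was posed by Hurwitz \cite{Hurwitz1} in 1898. Its history can be found in Shapiro's book \cite{Shapiro}.

Expanding the product shows $n*_Rn\leq n^2$. Radon \cite{Radon} and Hurwitz \cite{Hurwitz2} determined the formulas of size $[r,n,n]$. These correspond to representations of Clifford algebras, and for $n$ a power of $2$ the largest possible $r$ is $2\log_2n+O(1)$. Adding up such formulas gives
$$n*_Rn=O(n^2/\log n).$$
Many further formulas have been found inside twisted group algebras of $\F$-spaces, see \cite{Yuzvinsky,LMO}, but they do not change this order of magnitude.

The growth of $n*_Rn$ received new attention when Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY} related it to the complexity of non-commutative circuits, and proved that formulas with integer coefficients need $\Omega(n^{6/5})$ squares. Later Hrube\v{s} \cite{Hrubes} obtained the upper bound $O(n^{1.62})$ over $\mathbb{C}$ and over fields of positive characteristic. His construction depends on $-1$ being a sum of squares, and leaves the real case open. As far as we know, over $\mathbb{R}$ no bound of the form $o(n^2/\log n)$ has been proven. We show the following.

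\begin{theorem}\label{mainsquares}
For all sufficiently large $n$ and every commutative ring $R$ containing $\frac12$ we have
$$n*_Rn\leq n^2\exp\bigl(-(\log n)^{3/10}\bigr).$$
In particular, $n*_{\mathbb{R}}n=o(n^2/(\log n)^C)$ for every constant $C$.
\end{theorem}

So, where the construction of Hurwitz and Radon needs a number of variables exponential in $k$ to save a factor $k$ on the trivial formula, we need about $\exp((\log k)^{10/3})$ variables.

Our tools are the quasi-Clifford algebras of Gastineau-Hills \cite{quasi}. For a graph $\Gamma$, the algebra $\mathfrak{C}(\Gamma)$ is generated by the vertices of $\Gamma$, subject to
$$\begin{array}{lll}
v^2&=\one,&\\
vw&=-wv&\textrm{if } v \textrm{ and } w \textrm{ are adjacent},\\
vw&=wv&\textrm{otherwise}.
\end{array}$$
Cuypers \cite{Cuypers} describes these algebras as twisted group algebras, and reads off their structure from a quadratic space over $\F$. For Clifford algebras see also \cite{Ovsienko}. What matters to us is that the degree of a representation of $\mathfrak{C}(\Gamma)$ is governed by the $\F$-rank of the adjacency matrix of $\Gamma$, which can be far smaller than the number of vertices.

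Let $W$ be a finite $\F$-space and $\phi:W\rightarrow\F$ a function with $\phi(0)=0$. By $\rk(\phi)$ we denote the $\F$-rank of the matrix $(\phi(v+w))_{v,w\in W}$. A \emph{packing} of $(W,\phi)$ is a sequence of unit vectors $\xi_1,\dots,\xi_r\in\mathbb{R}^e$ with labels $w_1,\dots,w_r\in W$, such that for all $i\neq j$ we have
$$\langle\xi_i,\xi_j\rangle=0\quad\textrm{or}\quad\phi(w_i+w_j)=1.$$
We call $r$ the \emph{size}, $e$ the \emph{dimension} and $r/e$ the \emph{ratio} of the packing.

A packing of ratio $k$ provides a formula saving a factor $k$, with a number of variables exponential in $\rk(\phi)$. See Section \ref{sect:formulas}. Under tensor products the ratios multiply, but so, roughly, do the ranks, and hence this operation on its own gains nothing. The next result brings the rank down again, without changing the ratio.

\begin{theorem}\label{mainquadratic}
Let $\phi:\F^m\rightarrow\F$ be a function with $\phi(0)=0$, and suppose $(\F^m,\phi)$ has a packing of dimension $e$ and ratio $k$.

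Then the nondegenerate quadratic $\F$-space of $+$-type and dimension $2m$ has a packing of dimension $2^{m+1+\rk(\phi)/2}\,e$ and ratio $k$.
\end{theorem}

This is proven in Section \ref{sect:quadratic}. In the Sections \ref{sect:products} and \ref{sect:squares} we alternate it with tensor products and deduce Theorem \ref{mainsquares}.

In Section \ref{sect:converse} we show that, conversely, every real formula gives rise to a packing of a quadratic space. We do not know whether $n*_{\mathbb{R}}n=O(n^{2-\varepsilon})$ for some $\varepsilon>0$, and our method does not provide formulas with integer coefficients.

Packings are a form of the orthonormal representations of Lov\'asz \cite{Lovasz} and the projective packings of Roberson \cite{Roberson}, which are used to study zero-error communication. In Section \ref{sect:capacity} we obtain the following by-product.

\begin{theorem}\label{maincapacity}
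Let $Q$ be the nondegenerate quadratic form of $+$-type on $\F^{2m}$, and $\Delta_m$ the graph on $\F^{2m}$ in which distinct vectors $v,w$ are adjacent if and only if $Q(v+w)=0$.

Then $\Delta_m$ has Shannon capacity at most $2m+2$ and quantum independence number $2^m$.
\end{theorem}

\section{Quasi-Clifford algebras obtained from functions over $\F$}
\label{sect:algebras}

In this section we construct the matrices that are used in the rest of the paper. Their existence follows from the structure theory in \cite{quasi,Cuypers}. As we need them in an explicit form, we include the argument.

Let $V_m=\F^m\oplus\F^m$. For $v=(x,z)$ and $v'=(x',z')$ in $V_m$ we put
$$Q_m(v)=x\cdot z\quad\textrm{and}\quad f_m(v,v')=x\cdot z'+x'\cdot z.$$
So $Q_m$ is the nondegenerate quadratic form of $+$-type, with associated alternating form $f_m$. Let $\delta_b$, where $b\in\F^m$, be the standard basis of $\mathbb{R}^{2^m}$, and define the signed permutation matrix $P_v$ by
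$$P_v\,\delta_b=(-1)^{z\cdot b}\,\delta_{b+x}.$$
Then $P_vP_{v'}=(-1)^{z\cdot x'}P_{v+v'}$. As $P_v$ is orthogonal, we find
\begin{equation}\label{pauli}
P_vP_{v'}=(-1)^{f_m(v,v')}P_{v'}P_v\quad\textrm{and}\quad P_v^\top=(-1)^{Q_m(v)}P_v.
\end{equation}
Moreover, $\tr(P_v)=0$ for $v\neq0$.

For $v=(x,z)\in V_m$ let $\widehat{v}\in V_{m+1}$ be obtained by appending the coordinate $Q_m(v)$ to both $x$ and $z$. Then
\begin{equation}\label{hat}
Q_{m+1}(\widehat{v})=0\quad\textrm{and}\quad f_{m+1}(\widehat{v},\widehat{v'})=f_m(v,v').
\end{equation}

Now let $W$ be a finite $\F$-space and $\phi:W\rightarrow\F$ a function with $\phi(0)=0$. By $\Gamma_\phi$ we denote the graph with vertex set $W$ in which $v$ and $w$ are adjacent if and only if $\phi(v+w)=1$. Its adjacency matrix is alternating, so $\rk(\phi)$ is even. The algebra $\mathfrak{C}(\Gamma_\phi)$ has the following representation.

\begin{proposition}\label{representation}
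Let $s=2^{1+\rk(\phi)/2}$. There are symmetric signed permutation matrices $\gamma_w$ of order $s$, where $w\in W$, such that for all $v,w\in W$ we have
$$\gamma_w^2=\one\quad\textrm{and}\quad\gamma_v\gamma_w=(-1)^{\phi(v+w)}\gamma_w\gamma_v.$$
\end{proposition}

\begin{proof}
Let $U$ be the $\F$-space having the vertices of $\Gamma_\phi$ as a basis, and $f$ the alternating form on $U$ given by the adjacency matrix. Then $U/\Rad(f)$ is nondegenerate of dimension $2\rho=\rk(\phi)$, and hence isometric to $(V_\rho,f_\rho)$. So there are vectors $u_w\in V_\rho$ with $f_\rho(u_v,u_w)=\phi(v+w)$. By (\ref{pauli}) and (\ref{hat}), the matrices $\gamma_w=P_{\widehat{u_w}}$ are as required.
\end{proof}

We will apply this to the following functions. If $Q$ is a quadratic form on $V$ and $p\geq1$, we define $Q^{[p]}:V^p\rightarrow\F$ by
$$Q^{[p]}(v_1,\dots,v_p)=1+\prod_{a=1}^p\bigl(1+Q(v_a)\bigr).$$
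This function takes the value $1$ if and only if $Q(v_a)=1$ for at least one $a$. Notice that $Q^{[1]}=Q$.

\begin{lemma}\label{rank}
Let $Q$ be a quadratic form on an $\F$-space $V$ of even dimension $t$. Then the matrix $A=(1+Q(v+w))_{v,w\in V}$ has rank at most $t+2$, and
$$\rk(Q^{[p]})\leq(t+2)^p.$$
\end{lemma}

\begin{proof}
With $f$ the alternating form associated to $Q$ we have
$$1+Q(v+w)=(1+Q(v))+Q(w)+f(v,w).$$
The three summands define matrices of rank at most $1$, $1$ and $t$, respectively.

The matrix of $Q^{[p]}$ is the sum of the all-one matrix and the $p$-th Kronecker power of $A$. So its rank is at most $(t+2)^p+1$. As both this rank and $(t+2)^p$ are even, the lemma follows.
\end{proof}

\section{From packings to formulas}
\label{sect:formulas}

We call a packing \emph{dyadic} if its vectors have all their coordinates in $\mathbb{Z}[\frac12]$.

The idea behind the next proposition is due to Hrube\v{s} \cite{Hrubes}. He tensors products of Clifford generators with vectors that are orthogonal whenever the corresponding cross term does not vanish by itself. His vectors, however, are not real.

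\begin{proposition}\label{formula}
Suppose $(W,\phi)$ has a packing of size $r$ and dimension $e$, and let $s=2^{1+\rk(\phi)/2}$. Then there is a real formula of size $[r,s,es]$. If the packing is dyadic, the formula has coefficients in $\mathbb{Z}[\frac12]$.
\end{proposition}

\begin{proof}
Let $\xi_i$ be the vectors and $w_i$ the labels of the packing, and take the matrices $\gamma_w$ of Proposition \ref{representation}. For $x\in\mathbb{R}^r$ and $y\in\mathbb{R}^s$ put
$$z=\sum_{i=1}^r x_i\,\xi_i\otimes\gamma_{w_i}y\ \in\ \mathbb{R}^e\otimes\mathbb{R}^s.$$
Then
$$\langle z,z\rangle=\sum_{i,j}x_ix_j\,\langle\xi_i,\xi_j\rangle\; y^\top\gamma_{w_i}\gamma_{w_j}y.$$
The terms with $i=j$ add up to $\langle x,x\rangle\langle y,y\rangle$. If $i\neq j$ and $\langle\xi_i,\xi_j\rangle\neq0$, then $\phi(w_i+w_j)=1$. So $\gamma_{w_i}$ and $\gamma_{w_j}$ are anticommuting symmetric matrices. Their product is skew-symmetric, and the term vanishes.
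\end{proof}

\begin{corollary}\label{square}
Suppose $(W,\phi)$ has a dyadic packing of size $r$ and ratio $k$. Then
$$n*_Rn\leq 4n^2/k$$
for all $n\geq\max(r,2^{1+\rk(\phi)/2})$.
\end{corollary}

\begin{proof}
Let $e$ and $s$ be as in Proposition \ref{formula}. Divide $x_1,\dots,x_n$ into $\lceil n/r\rceil\leq 2n/r$ groups of at most $r$ variables, and $y_1,\dots,y_n$ into $\lceil n/s\rceil\leq 2n/s$ groups of at most $s$ variables. Applying the formula of size $[r,s,es]$ to each pair of groups, we need at most $4n^2e/r$ squares. The resulting identity is defined over $\mathbb{Z}[\frac12]$ and therefore holds over $R$.
\end{proof}

\begin{example}[Clifford algebras]\label{clifford}
Let $\phi(w)=1$ for all nonzero $w\in W$, so that $\Gamma_\phi$ is a complete graph. Taking the vector $1\in\mathbb{R}^1$ once for each label $w\in W$, we obtain a packing of dimension $1$ and ratio $|W|$. Here $\rk(\phi)\leq|W|$, and Corollary \ref{square} returns the bound $O(n^2/\log n)$.

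Packings of dimension $1$ can not do better. Indeed, their $r$ labels form a clique in $\Gamma_\phi$, which forces $\rk(\phi)\geq r-1$.
\end{example}

\section{From functions to quadratic forms}
\label{sect:quadratic}

In the previous section the algebra $\mathfrak{C}(\Gamma_\phi)$ acted on the variables $y$. We now build its representation into the vectors of the packing instead. The following result implies Theorem \ref{mainquadratic}.

\begin{theorem}\label{linearize}
Let $W=\F^m$, and let $\xi_1,\dots,\xi_r\in\mathbb{R}^e$ with labels $w_1,\dots,w_r$ be a packing of $(W,\phi)$. Let $s$ and the matrices $\gamma_w$ be as in Proposition \ref{representation}.

For $1\leq i\leq r$, for $z\in W$ and for $\psi$ in the standard basis of $\mathbb{R}^s$, give the vector
$$\eta_{i,z,\psi}=2^{-m/2}\sum_{b\in W}(-1)^{z\cdot b}\ \xi_i\otimes\delta_b\otimes\gamma_{b+w_i}\psi$$
the label $(w_i,z)\in V_m$.

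Then these vectors form a packing of $(V_m,Q_m)$ of size $2^msr$ and dimension $2^mse$. It is dyadic if the given packing is dyadic and $m$ is even.
\end{theorem}

\begin{proof}
We have
$$\langle\eta_{i,z,\psi},\eta_{j,z',\psi'}\rangle=2^{-m}\,\langle\xi_i,\xi_j\rangle\ \psi^\top S\,\psi',$$
where
$$S=\sum_{b\in W}(-1)^{(z+z')\cdot b}\ \gamma_{b+w_i}\gamma_{b+w_j}.$$

First assume $i=j$. Then $\gamma_{b+w_i}\gamma_{b+w_j}=\one$ for all $b$. So $S=2^m\one$ if $z=z'$, and $S=0$ otherwise. Hence the vectors with a fixed first index are orthonormal.

Next assume that $i\neq j$ and that the inner product is nonzero. Then $S\neq0$ and $\langle\xi_i,\xi_j\rangle\neq0$. With $d=w_i+w_j$, the latter implies $\phi(d)=1$. So $\gamma_{b+w_i}$ and $\gamma_{b+w_j}$ anticommute for \emph{every} $b\in W$. The substitution $b\mapsto b+d$ interchanges these two matrices, and we find
$$\begin{array}{ll}
S&=\displaystyle(-1)^{(z+z')\cdot d}\sum_{b\in W}(-1)^{(z+z')\cdot b}\ \gamma_{b+w_j}\gamma_{b+w_i}\\[4mm]
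&=-(-1)^{(z+z')\cdot d}\,S.
\end{array}$$
As $S\neq0$, this forces
$$Q_m\bigl((w_i,z)+(w_j,z')\bigr)=d\cdot(z+z')=1.$$

So we do have a packing. The remaining statements are immediate from the definition of the vectors.
\end{proof}

Notice that the rank of $\phi$ now only contributes to the dimension of the packing. By Lemma \ref{rank} the new function has rank at most $2m+2$, however large $\rk(\phi)$ may be.

\begin{remark}
In the language of non-local games, the above vectors describe a perfect quantum strategy. Two players receive $w$ and $w'$ with $\phi(w+w')=1$, and have to answer $z$ and $z'$ with $(w+w')\cdot(z+z')=1$. For the use of anticommuting observables in such strategies, see \cite{Slofstra,CleveMittal}.
\end{remark}

\section{Products of packings}
\label{sect:products}

The second operation that we need raises the ratio of a packing to a power.

\begin{proposition}\label{product}
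Suppose the quadratic space $(V,Q)$ has a packing of size $r$ and dimension $e$. Then $(V^p,Q^{[p]})$ has a packing of size $r^p$ and dimension $e^p$, which is dyadic if the given packing is.
\end{proposition}

\begin{proof}
Let $\xi_i$ be the vectors and $v_i$ the labels of the packing. Give the unit vector $\xi_{i_1}\otimes\dots\otimes\xi_{i_p}$ the label $(v_{i_1},\dots,v_{i_p})$. Suppose the vectors belonging to distinct sequences $(i_1,\dots,i_p)$ and $(j_1,\dots,j_p)$ are not orthogonal, and pick $a$ with $i_a\neq j_a$. Then $\langle\xi_{i_a},\xi_{j_a}\rangle\neq0$, and hence $Q(v_{i_a}+v_{j_a})=1$. So $Q^{[p]}$ takes the value $1$ on the sum of the two labels.
\end{proof}

By a packing of \emph{type} $(t,\kappa,\ell)$ we mean a dyadic packing of ratio $2^\kappa$ and dimension $2^\ell$ of a quadratic space of even dimension $t\geq2$.

The form $x_1^2+x_1x_2+x_2^2$ of $-$-type takes the value $1$ on all nonzero vectors of $\F^2$. So Example \ref{clifford} provides a packing of type $(2,2,0)$.

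\begin{corollary}\label{step}
Let $p\geq2$. If there is a packing of type $(t,\kappa,\ell)$, then there is also one of type $(2pt,p\kappa,\ell')$, where
$$\ell'\leq p\ell+(t+2)^p.$$
\end{corollary}

\begin{proof}
Apply Proposition \ref{product}, and then Theorem \ref{linearize} with $m=pt$ and $\phi=Q^{[p]}$. By Lemma \ref{rank} we find
$$\ell'\leq p\ell+pt+1+\tfrac12(t+2)^p.$$
Finally, $(t+2)^p\geq 2^p+p2^{p-1}t\geq 2(pt+1)$.
\end{proof}

\begin{example}
Start with the packing of type $(2,2,0)$. Its square is a packing of dimension $1$ and ratio $16$, belonging to the complete graph on $\F^4$, whose adjacency matrix has rank $16$. Theorem \ref{linearize} turns it into a packing of $(V_4,Q_4)$ of size $2^{17}$ and dimension $2^{13}$.

The square of this packing has size $2^{34}$ and dimension $2^{26}$, and $\rk(Q_4^{[2]})\leq100$. So Proposition \ref{formula} gives a formula of size $[2^{34},s,2^{26}s]$ with $s$ dividing $2^{51}$. For $n=2^{51}$ we obtain
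$$n*_Rn\leq n^2/256.$$
For comparison, the Hurwitz--Radon formula for this $n$ has size $[104,n,n]$.
\end{example}

\section{Formulas for sums of squares}
\label{sect:squares}

We now apply Corollary \ref{step} repeatedly. Taking $p=2$ in each step already saves more than any power of $\log n$.

\begin{proposition}\label{quarter}
For all $n\geq16$ we have
$$n*_Rn\leq4n^2\cdot2^{-(\frac14\log_2n)^{1/4}}.$$
\end{proposition}

\begin{proof}
Starting from type $(2,2,0)$ we obtain packings of type $(t_j,\kappa_j,\ell_j)$ with $\kappa_j=2^{j+1}$ and $t_j=2^{2j+1}$. As $\ell_{j+1}\leq2\ell_j+4t_j^2$, induction shows $\ell_j\leq t_j^2/2$.

The $j$-th packing has size $2^{\ell_j+\kappa_j}$, and its quadratic form has rank at most $t_j+2$. Both $\ell_j+\kappa_j$ and $2+t_j/2$ are at most $t_j^2=\kappa_j^4/4$. Choose $j$ maximal with $\kappa_j^4/4\leq\log_2n$. Then Corollary \ref{square} yields $n*_Rn\leq4n^22^{-\kappa_j}$, while the maximality of $j$ gives $4\kappa_j^4>\log_2n$.
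\end{proof}

In the above proof the last step determines the order of magnitude of $\ell_j$. In the earlier steps, where $t$ is still small, we can afford more factors. This improves the exponent.

\begin{proof}[Proof of Theorem \ref{mainsquares}]
Let $h\geq1$. Starting from type $(t_0,\kappa_0,\ell_0)=(2,2,0)$, we apply Corollary \ref{step} in total $10h$ times, in five consecutive stages. Table \ref{stages} lists the value of $p$ and the number of steps in each stage. A step multiplies $t$ by $2p$ and $\kappa$ by $p$. So, at the end of a stage we have $t=2T^h$ and $\kappa=2K^h$, with $T$ and $K$ as in the table. All entries in its last column are smaller than $2^{36}$.

\begin{table}[h]
\begin{tabular}{|l|l|l|l|l|}
\hline
$p$&Steps&$T$&$K$&$T^p/K$\\
\hline\hline
$8$&$h$&$16$&$8$&$2^{29}$\\
$5$&$h$&$160$&$40$&$5^4\cdot2^{22}$\\
$4$&$h$&$1280$&$160$&$5^3\cdot2^{27}$\\
$3$&$2h$&$46080$&$1440$&$45^2\cdot2^{25}$\\
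$2$&$5h$&$46080\cdot2^{10}$&$46080$&$45\cdot2^{30}$\\
\hline
\end{tabular}
\medskip
\caption{The five stages of the construction.}\label{stages}
\end{table}

Consider a step from $(t_j,\kappa_j,\ell_j)$ to $(t_{j+1},\kappa_{j+1},\ell_{j+1})$ with $p$ factors. Since $t_j+2\leq t_{j+1}$, we have
$$\frac{\ell_{j+1}}{\kappa_{j+1}}\leq\frac{\ell_j}{\kappa_j}+\frac{t_{j+1}^p}{\kappa_{j+1}}.$$
Within a stage the quotient $t^p/\kappa$ increases. So the last term is bounded by its value at the end of the stage, which is
$$2^{p-1}(T^p/K)^h\leq2^{7+36h}.$$
Summing over all steps, we find that the final packing has a type $(t,\kappa,\ell)$ with
$$\kappa=2\cdot46080^h,\qquad t=2^{10h}\kappa,\qquad\ell\leq10h\cdot2^{7+36h}\kappa.$$

Put $M=2^{36}\cdot46080$. Then both $\ell+\kappa$ and $2+t/2$ are at most $2^{12}hM^h$. By Lemma \ref{rank} and Corollary \ref{square} we obtain
\begin{equation}\label{bound}
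n*_Rn\leq4n^22^{-\kappa}\qquad\textrm{whenever}\qquad\log_2n\geq2^{12}hM^h.
\end{equation}

Define $\theta$ by $M^\theta=46080$. As $46080=45\cdot2^{10}$ and $45^7>2^{38}$, we have $46080^7>2^{108}$. This means $46080^{10}>M^3$, and hence $\theta>3/10$.

Now let $n$ be large, and choose $h$ maximal subject to the condition in (\ref{bound}). Then $h=O(\log\log n)$ and $\log_2n<2^{12}(h+1)M^{h+1}$. So, for some absolute constant $c>0$,
$$\kappa=2M^{\theta h}\geq c\left(\frac{\log n}{\log\log n}\right)^{\theta}.$$
Since $\theta>3/10$, we find $4\cdot2^{-\kappa}\leq\exp(-(\log n)^{3/10})$ for all sufficiently large $n$. Together with (\ref{bound}) this proves the theorem.
\end{proof}

\section{Packings obtained from formulas and from groups}
\label{sect:converse}

Proposition \ref{formula} has a converse. Its proof uses averaging over the matrices $P_v$, a standard device in quantum information theory.

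\begin{proposition}\label{converse}
Suppose there is a real formula of size $[r,2^m,N]$. Then $(V_m,Q_m)$ has a packing of size $4^mr$ and dimension $2^mN$, and hence of ratio $2^mr/N$.
\end{proposition}

\begin{proof}
Write the formula as $z=\sum_ix_iM_iy$, where the $M_i$ are $N\times2^m$ matrices. Then
$$M_i^\top M_j+M_j^\top M_i=2\delta_{ij}\one.$$
Equip the space of $N\times2^m$ matrices with the inner product $\tr(X^\top Y)$, and give the unit vector $2^{-m/2}M_iP_v$ the label $v\in V_m$. The inner product of the vectors belonging to $(i,v)$ and $(j,w)$ equals
$$\pm2^{-m}\,\tr(M_i^\top M_jP_{v+w}).$$
If $Q_m(v+w)=0$, then $P_{v+w}$ is symmetric, so we may replace $M_i^\top M_j$ by its symmetric part $\delta_{ij}\one$. The trace then vanishes, unless $i=j$ and $v=w$.
\end{proof}

So, up to a constant factor in the saving and a polynomial change in the number of variables, real formulas and packings of quadratic spaces over $\F$ achieve the same.

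We end this section with packings of exponentially large ratio on which a symplectic group acts. They are not needed for our main results.

\begin{example}[Symplectic groups]\label{cuspidal}
Let $j\geq1$, $m=j^2+j+1$ and $G=\mathrm{Sp}(V_m,f_m)$. For a nonzero vector $v$, let $N_v$ be the kernel of the action of the stabilizer $G_v$ on $v^\perp/\langle v\rangle$. So $G_v/N_v$ is isomorphic to $\mathrm{Sp}(2m-2,2)$.

We use the following result of Lusztig, see \cite{Lusztig} and \cite[Sections 13.7 and 13.8]{Carter}. The group $\mathrm{Sp}(2j(j+1),2)$ has a cuspidal unipotent representation $\sigma$. Inflating $\sigma$ to $G_v$ and inducing it to $G$ gives a sum of two irreducible representations, whose degrees have quotient $2^{2j+1}$.

Let $E$ be the smaller of the two, equipped with a $G$-invariant inner product. By Frobenius reciprocity it contains a $G_v$-submodule $E_v$ isomorphic to $\sigma$. Put $E_{gv}=gE_v$ for $g\in G$.

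Suppose $w\neq v$ is nonzero and $f_m(v,w)=0$. Choose $v'$ with $f_m(v,v')=1$ and $f_m(w,v')=0$, and let $U=\langle v,v'\rangle^\perp$. Then $\mathrm{Sp}(U)$ is a complement to $N_v$ in $G_v$, and $N_w\cap\mathrm{Sp}(U)$ is the unipotent radical of the stabilizer of $w$ in $\mathrm{Sp}(U)$. This group acts trivially on $E_w$. It leaves $E_v$ invariant and, $\sigma$ being cuspidal, fixes no nonzero vector there. Hence $E_v\perp E_w$.

Now view $E$ as a real Euclidean space, choose an orthonormal basis in each $E_v$, and give its vectors the label $\widehat{v}$. By (\ref{hat}) we obtain a packing of $(V_{m+1},Q_{m+1})$ of ratio
$$(4^m-1)\dim\sigma/\dim E=2^{2j+1}+1.$$
For $j=1$ the spaces $E_v$ are spanned by the $63$ pairs of roots of type $E_7$.
\end{example}

\section{Polar graphs and zero-error capacity}
\label{sect:capacity}

The \emph{Shannon capacity} of a graph $\Delta$ is the supremum of the numbers $\alpha_n^{1/n}$, where $\alpha_n$ is the independence number of the $n$-th strong power of $\Delta$. Haemers \cite{Haemers} has shown that it is at most the rank of any matrix, over any field, that is indexed by the vertices, has nonzero diagonal entries, and vanishes on all pairs of distinct non-adjacent vertices.

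The \emph{quantum independence number} of $\Delta$, see \cite{MR}, is the largest $k$ for which there are orthogonal projections $\Pi_{i,v}$ on a nonzero finite dimensional Hilbert space, where $1\leq i\leq k$ and $v$ is a vertex, such that
$$\begin{array}{ll}
\sum_v\Pi_{i,v}=\one&\textrm{for all } i,\\[1mm]
\Pi_{i,v}\Pi_{j,w}=0&\textrm{if } i\neq j, \textrm{ and } v,w \textrm{ are equal or adjacent}.
\end{array}$$
Given shared entanglement, such projections allow one to send one of $k$ messages without error by a single use of a channel with confusability graph $\Delta$.

\begin{proof}[Proof of Theorem \ref{maincapacity}]
The matrix $(1+Q_m(v+w))_{v,w\in V_m}$ satisfies the conditions of Haemers for $\Delta_m$. By Lemma \ref{rank} its rank is at most $2m+2$.

Now apply Theorem \ref{linearize} to the packing of Example \ref{clifford} with $W=\F^m$. So $e=1$, and $w_1,\dots,w_{2^m}$ are the elements of $W$. For each $i$, the $2^ms$ vectors $\eta_{i,z,\psi}$ form an orthonormal basis of the whole space. For $v=(w_i,z)$ let $\Pi_{i,v}$ be the projection onto the span of the vectors $\eta_{i,z,\psi}$, and put $\Pi_{i,v}=0$ for all other $v$. The first of the above conditions is then clear, and the second is the packing property. So the quantum independence number is at least $2^m$.

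On the other hand, the cosets of $\{0\}\oplus\F^m$ partition $\Delta_m$ into $2^m$ cliques. In any family of projections as above, those $\Pi_{i,v}$ with $v$ in a given clique are mutually orthogonal, so their sum is at most $\one$. Summing over the cliques gives $k\leq2^m$.
\end{proof}

\begin{remark}
Leung, Man\v{c}inska, Matthews, Ozols and Roy \cite{LMMOR} discovered that entanglement can increase the zero-error capacity. They combined the $E_7$ configuration of Example \ref{cuspidal} with the rank bound for symplectic graphs, which goes back to Peeters \cite{Peeters}. Bri\"et, Buhrman and Gijswijt \cite{BGG} found an infinite family in which the capacity with entanglement exceeds a fixed power, larger than $1$, of the Shannon capacity. For the graphs $\Delta_m$ the gap is exponential.
\end{remark}

\end{document}
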